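\documentclass[11pt,a4paper]{article}
\title{\bf Measure preserving flows generated by second order SDE
with force in $H^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\L{\mathcal{L}}
\def\M{\mathcal{M}}
\def\D{\mathcal{D}}
\def\d{\textup{d}}
\def\ch{{\bf 1}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\osc}{osc}
\def\Proof.{\noindent{\bf Proof. }}
\def\fin{\hfill$\square$}
\newcommand{\ra}{\rightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
We study Newton's equation with a rough force and a noise which may be
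degenerate or absent. If the force belongs to $L^2_tH^{1/2}_{loc}$, the
diffusion coefficient belongs to $L^2_tH^1_{loc}$ and both have linear
growth, we show that the equation generates a unique flow on the phase
space, which preserves the Lebesgue measure and is almost everywhere
injective. The exponent $1/2$ is sharp: below it there may be no
absolutely continuous flow at all. Without noise, this closes the gap
between $1/2$ and $3/4$ left by Champagnat and Jabin.
\end{abstract}

\section{Introduction}

Let $b:[0,1]\times\R^d\ra\R^d$ and $\sigma:[0,1]\times\R^d\ra\M_{d,m}$
be Borel functions, and let $w$ be an $m$-dimensional Brownian motion
on a filtered probability space with probability $\P$. We consider the
second order stochastic differential equation (SDE)
  \begin{equation}\label{SDE}
  \d X_t=V_t\,\d t,\qquad \d V_t=b_t(X_t)\,\d t+\sigma_t(X_t)\,\d w_t
  \end{equation}
for the process $Z_t=(X_t,V_t)\in\R^{2d}$. The case $\sigma=0$ is
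Newton's equation. For smooth coefficients the solutions form a flow of
diffeomorphisms which preserves the Lebesgue measure $\L$ on $\R^{2d}$.
The question is how much regularity of the force $b$ is needed for such
a flow to exist.

There are two general ways to obtain an absolutely continuous flow from
an irregular drift. The first is the theory of DiPerna--Lions
\cite{DL} and Ambrosio \cite{Ambrosio04}. It was made quantitative in
\cite{CDL} and extended to SDE with Sobolev coefficients in
\cite{FLT,Zhang10}. It requires one full derivative of the drift, which
for \eqref{SDE} means a Sobolev or $BV$ force \cite{Bouchut}. The second
way is to use the noise. Luo \cite{Luo} proved that a measurable drift
suffices if the diffusion is non-degenerate and Sobolev, under
exponential integrability conditions on its gradient and on the
divergences. In \eqref{SDE} the Euclidean divergences vanish, but the
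noise is always degenerate, since it does not act on $X$.

It is known, however, that \eqref{SDE} needs less than one derivative.
For $\sigma=0$, Champagnat and Jabin \cite{CJ} constructed a flow for
bounded time independent forces in $H^{3/4}$, unique among the limits of
smooth approximations. They showed by an example that their stability
estimate fails below the exponent $1/2$, and left the intermediate range
open. See \cite{JM} for a related result on relativistic particles. When
$\sigma\sigma^\ast$ is uniformly positive, strong well-posedness is
known for drifts with about $2/3$ of a derivative in $x$, in H\"older or
Sobolev scales \cite{Chaudru,FFPV,WZ,Zhang18}; these works also allow
the drift to depend on $v$. We know of no improvement of the exponents
$3/4$ and $2/3$ in general dimension.

We call a jointly measurable map $Z_t(z,\omega)$ a {\it regular flow}
of \eqref{SDE} if, for a.e. $z\in\R^{2d}$, $Z_\cdot(z)$ is a continuous
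adapted solution starting from $z$, and if there is a constant $M$ such
that almost surely $(Z_t)_\#\L\leq M\L$ for all $t$. Our main result is

\begin{theorem}\label{main}
Assume that
  \begin{enumerate}
  \item[\rm(i)] $b\in L^2\big([0,1];H^{1/2}_{loc}(\R^d)\big)$;
  \item[\rm(ii)] $\sigma\in L^2\big([0,1];H^1_{loc}(\R^d)\big)$;
  \item[\rm(iii)] $|b_t(x)|+\|\sigma_t(x)\|\leq L_t(1+|x|)$ for some
  $L\in L^2([0,1])$.
  \end{enumerate}
Then \eqref{SDE} has a regular flow $Z$, unique up to
$\L\times\P$-negligible sets. Almost surely, for every $t\in[0,1]$, the
map $Z_t$ preserves $\L$ and is injective on a set of full measure.
Uniqueness holds without {\rm(iii)}.
\end{theorem}

No non-degeneracy is assumed. For $\sigma=0$ the theorem lowers the
exponent of \cite{CJ} to the endpoint $1/2$, allows time dependent
forces, and gives uniqueness among all regular flows. The next result
shows that the exponent cannot be lowered further, even with additive
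noise. By a {\it selection} we mean a Borel map which assigns to a.e.
$z$ a solution $Z_\cdot(z)$ starting from $z$.

\begin{theorem}\label{sharp}
{\rm(a)} For every $d\geq1$ there is a force $b$, belonging to
$L^2([0,1];C^\theta_b(\R^d))$ for all $\theta<1/2$, with the following
property. For every constant matrix $\sigma$, every continuous path $w$
and every selection, the measure $(Z_1)_\#\L$ is singular.

{\rm(b)} For $d\geq2$ and $\sigma=0$ there is a time independent force
$b$, belonging to $H^\theta_{loc}\cap L^p_{loc}$ for all $\theta<1/2$
and $p<\infty$, and a non-empty open set $O\subset\R^{2d}$, such that
$(Z_1)_\#(\ch_O\L)$ is singular for every selection.

In both cases \eqref{SDE} has no regular flow.
\end{theorem}

The force in (a) satisfies (iii) and belongs to $L^2_tH^\theta_{loc}$
for all $\theta<1/2$. The force in (b) is unbounded, and we do not
settle sharpness among forces which are both bounded and time
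independent. As a by-product of the method we also improve the
H\"older exponent $2/3$, for forces which do not depend on $v$.

\begin{theorem}\label{holder}
Let $\sigma$ be constant with $\sigma\sigma^\ast$ invertible, and let
$b\in L^\infty([0,1];C^\theta_b(\R^d))$ with $\theta\in(1/2,1)$. Then
for every starting point \eqref{SDE} has a pathwise unique strong
solution.
\end{theorem}

The separation of two trajectories is governed by integrals of the form
$\int\nabla b_t(X_t)\,\d t$. Bounding them is dual to a velocity
averaging lemma. Such lemmas gain half a derivative for free transport
\cite{GLPS}, but only a quarter in the presence of a rough force
\cite{DLVM}, which matches the exponent $3/4$. Our main observation is
that the full half derivative is gained on {\it any set of trajectories
along which these same integrals are not too large}. This allows the
estimate to be closed. At resolution $2^{-N}$ we find that a typical
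trajectory has only $o(N)$ bad time intervals, each of which costs a
bounded factor.

The positive commutator used below adapts the multiplier of Jabin, Lin
and Tadmor \cite{JLT}. The idea that a loss $2^{o(N)}$ is enough comes
from \cite{CDL}. Averaging the force along trajectories is the starting
point of \cite{CJ}, and of \cite{CG} in regularization by noise. The
counterexample belongs to the family of constructions with infinitely
many scales going back to \cite{Depauw}; see \cite{EL} for piecewise
linear shears and \cite{HCR} for first order SDE.

In Section 2 we prove the averaging estimate, which is deterministic.
Section 3 derives a stability theorem from it. Section 4 contains the
proof of Theorem \ref{main}, its consequences for the Gaussian measure
and the Liouville equation, and the proof of Theorem \ref{holder}.
Theorem \ref{sharp} is proved in Section 5.

\section{An a priori estimate}

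Dyadic intervals are closed and contained in $[0,1]$. For a dyadic
interval $I$, let $\D_n(I)$ be the set of its $2^n$ dyadic subintervals
of length $2^{-n}|I|$. For a continuous function $A$ we write $A(J)$ for
its increment over $J$ and $\osc_JA=\sup_{s,t\in J}|A_t-A_s|$. We also
write $\|g\|_J=\|g\|_{L^2(J\times\R^d)}$. Given nonnegative numbers
$u_J$ indexed by dyadic intervals, we set
  \begin{equation}\label{defU}
  U_I^2=\sum_{n\geq0}2^{-n/2}\sum_{J\in\D_n(I)}u_J^2.
  \end{equation}
Then $u_I\leq U_I$, and $U_J\leq2^{n/4}U_I$ for $J\in\D_n(I)$, that is,
  \begin{equation}\label{mono}
  |J|\,U_J\leq 2^{-3n/4}\,|I|\,U_I.
  \end{equation}
For two curves $(X,V)$ and $(X',V')$ we always put $p=X'-X$ and
$q=V'-V$.

\begin{lemma}\label{boot}
Let $q$ be continuous and $\dot p=q$ on an interval $J$. Suppose that
$\ell,\bar u,\Delta\geq0$, $|J|\bar u\leq1/20$ and
  $$\osc_Jq\leq\bar u\Big(\ell+\sup_J|p|+\int_J|q|\,\d t\Big)+\Delta.$$
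Then $\osc_Jq\leq2\bar u\big(\ell+|p_s|+2|J|\,|q_s|\big)+2\Delta$ for
every $s\in J$.
\end{lemma}

\Proof. We have $\sup_J|p|+\int_J|q|\leq|p_s|+2|J|(|q_s|+\osc_Jq)$, and
the resulting term $2|J|\bar u\osc_Jq$ is absorbed by the left hand
side. \fin

\medskip

The following averaging estimate involves no equation for $V$.

\begin{theorem}\label{averaging}
Let $I$ be a dyadic interval, $\ell\in(0,1]$, and $(E,\eta)$ a measure
space. Let $Z(e)=(X(e),V(e))$, $e\in E$, be a measurable family of
continuous curves on $I$, with $\dot X=V$, $|Z_t|\leq R$ and
$(Z_t)_\#\eta\leq M\L$ for all $t\in I$. Suppose that there are
measurable functions $u_J\geq0$ on $E$ such that $|I|U_I\leq1/40$ and,
for $\eta\times\eta$-a.e. $(e,e')$ and all dyadic $J\subset I$,
  \begin{equation}\label{hyp}
  \osc_Jq\leq\big(u_J(e)+u_J(e')\big)
  \Big(\ell+\sup_J|p|+\int_J|q|\,\d t\Big).
  \end{equation}
If $g\in L^2(I\times\R^d)$ and the Fourier transform of each $g_t$ is
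supported in $\{1/2\leq\ell|\xi|\leq2\}$, then
  \begin{equation}\label{gain}
  \Big\|\int_Ig_t(X_t)\,\d t\Big\|_{L^2(\eta)}\leq C\ell^{1/2}\|g\|_I,
  \end{equation}
where $C$ depends only on $d,R$ and $M$.
\end{theorem}

\Proof. Let $h=|I|$. By the Cauchy--Schwarz inequality and the bound on
$(Z_t)_\#\eta$, the left hand side is at most $Ch^{1/2}\|g\|_I$. So we
may assume $\mu_0:=\ell/h<1$. Fix a real function $f$ with
$\|f\|_{L^2(\eta)}=1$, and let $f_t$ be the density of
$(Z_t)_\#(f\eta)$. Then $\|f_t\|_{L^2(\R^{2d})}^2\leq M$.

{\it Step 1: the multiplier.} Let $\phi=\phi_1\ast\phi_1$, where
$\phi_1$ is a smooth even probability density supported in
$\{|x|\leq1/2\}$. Then $\hat\phi\geq0$ everywhere and $\hat\phi>0$ on
$\{|\xi|\leq2\}$. Put $\phi_\ell=\ell^{-d}\phi(\cdot/\ell)$, let $G_\mu$
be the centered Gaussian density with covariance $\mu^2\textup{Id}$, and
define
  $$a_\mu(p,q)=\frac\ell\mu\,\<\nabla\phi_\ell(p),q\>\,G_\mu(q),\qquad
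  a=\int_{\mu_0}^1a_\mu\,(1-\mu)\,\frac{\d\mu}\mu.$$
In the Fourier variables $(\xi,\zeta)$ dual to $(p,q)$,
  $$\hat a_\mu=\ell\mu\,\<\xi,\zeta\>\,\hat\phi(\ell\xi)\,
  e^{-\mu^2|\zeta|^2/2}.$$
Since $\int_0^\infty|\zeta|e^{-\mu^2|\zeta|^2/2}\d\mu$ is bounded, we
have $|\hat a|\leq C$. With $k(\mu)=\mu e^{-\mu^2|\zeta|^2/2}$,
  $$\<\xi,\nabla_\zeta\hat a_\mu\>
  =\ell\mu\,\hat\phi(\ell\xi)\big(|\xi|^2-\mu^2\<\xi,\zeta\>^2\big)
  e^{-\mu^2|\zeta|^2/2}
  \geq\ell\mu\,|\xi|^2\hat\phi(\ell\xi)\,k'(\mu).$$
An integration by parts gives
  $$\int_{\mu_0}^1(1-\mu)k'(\mu)\,\d\mu\geq\int_0^1k\,\d\mu-2\mu_0
  \geq\frac c{1+|\zeta|^2}-2\mu_0.$$
As $\ell|\xi|^2\hat\phi(\ell\xi)\leq C/\ell$ and $\mu_0/\ell=1/h$, it
follows that
  \begin{equation}\label{positive}
  \<\xi,\nabla_\zeta\hat a\>\geq
  \frac c\ell\,\frac{\ch_{\{1/2\leq\ell|\xi|\leq2\}}}{1+|\zeta|^2}
  -\frac Ch.
  \end{equation}

For a pair of curves and an interval $J=[t_0,t_1]$, define the remainder
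  $$\mathcal R_\mu(J)=a_\mu(p_{t_1},q_{t_1})-a_\mu(p_{t_0},q_{t_0})
  -\int_J\<q_t,\nabla_pa_\mu(p_t,q_t)\>\,\d t.$$
It is additive in $J$. We take $J=I$, multiply by $f(e)f(e')$, and
integrate in $e,e'$ and $\mu$. For an even kernel $K$,
  $$\iint f(e)f(e')K(p_t,q_t)\,\d\eta\,\d\eta
  =(2\pi)^{-2d}\int\hat K\,|\hat f_t|^2\,\d\xi\,\d\zeta,$$
and the Fourier transform of $\<q,\nabla_pa\>$ is
$-\<\xi,\nabla_\zeta\hat a\>$. Hence \eqref{positive} and
$|\hat a|\leq C$ yield
  \begin{equation}\label{virial}
  \frac1\ell\int_I\!\int_{\{1/2\leq\ell|\xi|\leq2\}}
  \frac{|\hat f_t|^2}{1+|\zeta|^2}\,\d\xi\,\d\zeta\,\d t
  \leq C+C\int_{\mu_0}^1\!\iint|f(e)f(e')\mathcal R_\mu(I)|
  \,\d\eta\,\d\eta\,\frac{\d\mu}\mu.
  \end{equation}

{\it Step 2: the remainder.} Let $2^n\mu_0\leq\mu<2^{n+1}\mu_0$ and
$J=[t_0,t_1]\in\D_n(I)$, so that $\ell\leq|J|\mu<2\ell$. Write
$\bar u=u_J(e)+u_J(e')$. By \eqref{mono}, $|J|\bar u\leq1/20$.

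The remainder $\mathcal R_\mu(J)$ vanishes unless $|p_s|\leq\ell$ for
some $s\in J$. In that case Lemma \ref{boot} gives
  $$\osc_Jq\leq4\bar u|J|(\mu+|q_s|)\leq\tfrac15(\mu+|q_s|).$$
Put $\Lambda=1+|q_{t_0}|/\mu$. We deduce that
$\frac23\Lambda\leq1+|y|/\mu\leq\frac32\Lambda$ for all $y$ in the
convex hull of the values of $q$ on $J$, and that
  \begin{equation}\label{local}
  \osc_Jq\leq5\bar u|J|\mu\Lambda,\qquad\int_J|q|\,\d t\leq3\ell\Lambda,
  \qquad|p_{t_0}|\leq4\ell\Lambda.
  \end{equation}
Applying the chain rule to $t\mapsto a_\mu(p_t,q_{t_0})$, we can write
  $$\mathcal R_\mu(J)=a_\mu(p_{t_1},q_{t_1})-a_\mu(p_{t_1},q_{t_0})
  -\int_J\big\<q_t,\nabla_pa_\mu(p_t,q_t)
  -\nabla_pa_\mu(p_t,q_{t_0})\big\>\,\d t.$$
Moreover
  $$|\nabla_qa_\mu|+\ell|\nabla_p\nabla_qa_\mu|\leq
  C\ell^{-d}\mu^{-d-1}(1+|q|/\mu)^{-2d-3}.$$
Together with \eqref{local} this gives
$|\mathcal R_\mu(J)|\leq C\bar u|J|\,K_\mu(p_{t_0},q_{t_0})$, where
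  $$K_\mu(p,q)=(\ell\mu)^{-d}(1+|q|/\mu)^{-2d-1}\,
  \ch_{\{|p|\leq4\ell(1+|q|/\mu)\}}.$$
The integral of $K_\mu$ over $\R^{2d}$ depends only on $d$. Since
$(Z_{t_0})_\#\eta\leq M\L$, Schur's test shows that
  $$\iint|f(e)f(e')\mathcal R_\mu(J)|\,\d\eta\,\d\eta
  \leq C|J|\,\|fu_J\|_{L^2(\eta)}.$$
By \eqref{defU}, $\sum_{J\in\D_n(I)}u_J^2\leq2^{n/2}h^{-2}$. Summing
over $J\in\D_n(I)$ with the Cauchy--Schwarz inequality, we obtain
  $$\iint|f(e)f(e')\mathcal R_\mu(I)|\,\d\eta\,\d\eta
  \leq C\,2^{-n}h\cdot2^{n/2}\cdot2^{n/4}h^{-1}=C2^{-n/4}.$$
Thus the right hand side of \eqref{virial} is bounded by a constant.

{\it Step 3: duality.} Take $\chi\in C_c^\infty(\R^d)$ equal to $1$ on
$\{|v|\leq R\}$. By Plancherel's theorem and \eqref{virial},
  $$\Big|\int_Ef\int_Ig_t(X_t)\,\d t\,\d\eta\Big|
  =\Big|\int_I\!\int f_t(x,v)g_t(x)\chi(v)\,\d x\,\d v\,\d t\Big|
  \leq C\|\chi\|_{H^1}\|g\|_I\,\ell^{1/2}.$$
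As $f$ is arbitrary, \eqref{gain} follows. \fin

\section{Stability theorem}

In this section we assume only (i) and (ii) of Theorem \ref{main}. A
{\it regular family} consists of a $\sigma$-finite measure space
$(E,\eta)$ and a jointly measurable map $Z_t(e,\omega)$ such that
$Z_\cdot(e)$ is a continuous adapted solution of \eqref{SDE} for a.e.
$e$, and almost surely $(Z_t)_\#\eta\leq M\L$ for all $t$. Regular flows
are examples. We put $\Q=\eta\times\P$. Stochastic integrals are taken
jointly measurable in $(e,\omega)$, see \cite{SY}.

Fix $R>0$. From now on $C$ depends only on $d,m,R$ and $M$. Let $\tau$
be the first time at which $|Z_t|\geq R$, and let
  $$\Gamma=\Big\{(e,\omega):\sup_{t\leq1}|Z_t|<R\Big\}.$$
Then $\Q(\Gamma)\leq C$ and, almost surely,
  \begin{equation}\label{occupation}
  \int_E\int_J\ch_{\{|Z_t|<R\}}|g_t(X_t)|^2\,\d t\,\d\eta\leq C\|g\|_J^2.
  \end{equation}
The Cauchy--Schwarz and Doob inequalities therefore give
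  \begin{equation}\label{trivial}
  \begin{split}
  \Big\|\osc_J\int_0^{\cdot\wedge\tau}g_t(X_t)\,\d t\Big\|_{L^2(\Q)}
  &\leq C|J|^{1/2}\|g\|_J,\\
  \Big\|\osc_J\int_0^{\cdot\wedge\tau}g_t(X_t)\,\d w_t\Big\|_{L^2(\Q)}
  &\leq C\|g\|_J.
  \end{split}
  \end{equation}

Let $\chi\in C_c^\infty(\R^d)$ be equal to $1$ on $\{|x|\leq R\}$, and
let $\chi b=\sum_{j\geq0}b^j$ and $\chi\sigma=\sum_{j\geq0}\sigma^j$ be
the Littlewood--Paley decompositions in $x$. The $j$-th terms have
spectrum in $\{|\xi|\leq2^{j+1}\}$ and, if $j\geq1$, in
$\{|\xi|\geq2^{j-1}\}$. Fix an integer $N\geq1$ and set
  $$c_j(I)^2=2^j\|b^j\|_I^2+4^j\|\sigma^j\|_I^2,\qquad
  \Sigma_N(I)=\sum_{j\geq0}(1+j)\,2^{-(j-N)_+/3}c_j(I).$$
We omit $I$ when $I=[0,1]$. Minkowski's inequality gives
  \begin{equation}\label{additive}
  \sum_{J\in\D_n(I)}\Sigma_N(J)^2\leq\Sigma_N(I)^2.
  \end{equation}
Assumptions (i) and (ii) imply $\sum_jc_j^2<\infty$. For $k\leq N$, the
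Cauchy--Schwarz inequality gives
$\Sigma_N\leq Ck^{3/2}(\sum_jc_j^2)^{1/2}+CN^{3/2}(\sum_{j\geq k}c_j^2)^{1/2}$.
Hence
  \begin{equation}\label{littleo}
  \Sigma_N=o(N^{3/2})\quad\mbox{as }N\ra\infty,
  \end{equation}
uniformly when $(\chi b,\chi\sigma)$ ranges over a compact subset of
$L^2_tH^{1/2}\times L^2_tH^1$.

For a multi-index $\alpha$, define
  $$A^{j,\alpha}_t=2^{-j|\alpha|}\Big(\int_0^{t\wedge\tau}
  \partial^\alpha b^j_s(X_s)\,\d s+\int_0^{t\wedge\tau}
  \partial^\alpha\sigma^j_s(X_s)\,\d w_s\Big)$$
and
  \begin{equation}\label{defu}
  u_J=\sum_{j\geq0}2^{j\wedge N}\sum_\alpha\frac{1+|\alpha|}{\alpha!}
  \osc_JA^{j,\alpha}.
  \end{equation}
Let $U_I$ be given by \eqref{defU}. Note that
$\|2^{-j|\alpha|}\partial^\alpha b^j\|_J\leq2^{|\alpha|}\|b^j\|_J$, and
likewise for $\sigma^j$, while
$\sum_\alpha(1+|\alpha|)2^{|\alpha|}/\alpha!<\infty$. So \eqref{trivial}
gives
  $$\|u_J\|_{L^2(\Q)}\leq C2^N\sum_j(\|b^j\|_J+\|\sigma^j\|_J).$$
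By Minkowski's inequality, $U_{[0,1]}<\infty$ almost everywhere. In the
same way, \eqref{trivial} shows that $V_t-V_0=\sum_jA^{j,0}_t$ uniformly
in $t$, a.e. on $\Gamma$.

Now let $Z'$ be a second regular family, with the same Brownian motion
and constant $M$, for coefficients $(b',\sigma')$ satisfying (i) and
(ii). Its associated objects carry a prime. Define
  $$D^j_t=\int_0^{t\wedge\tau'}(b'^j_s-b^j_s)(X'_s)\,\d s
  +\int_0^{t\wedge\tau'}(\sigma'^j_s-\sigma^j_s)(X'_s)\,\d w_s,\qquad
  \Delta_N=\sum_{j\leq N}\osc_{[0,1]}D^j.$$
By \eqref{trivial},
  \begin{equation}\label{Delta}
  \|\Delta_N\|_{L^2(\Q')}\leq CN\big(\|\chi(b-b')\|_{[0,1]}
  +\|\chi(\sigma-\sigma')\|_{[0,1]}\big).
  \end{equation}
We say that a statement holds {\it for almost all pairs} if, for every
$e\in E$ and $e'\in E'$ outside two negligible sets, it holds almost
surely on the event $\{(e,\omega)\in\Gamma,\,(e',\omega)\in\Gamma'\}$.
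By Fubini's theorem, it can then be used under any measure on
$E\times E'$ with absolutely continuous marginals.

\begin{lemma}\label{pair}
For almost all pairs and every dyadic $J$,
  $$\osc_Jq\leq(u_J+u'_J)\Big(2^{-N}+\sup_J|p|+\int_J|q|\,\d t\Big)
  +\Delta_N.$$
\end{lemma}

\Proof. Put $r=2^{-N}+\sup_J|p|$ and let $J'=[s,t]\subset J$. We have
$q(J')=\sum_j\big(A'^{j,0}(J')-A^{j,0}(J')\big)$.

If $2^jr>1$, then $1\leq r2^{j\wedge N}$, so the $j$-th term is bounded
by
  $$r\,2^{j\wedge N}\big(\osc_JA^{j,0}+\osc_JA'^{j,0}\big).$$

If $2^jr\leq1$, then $j\leq N$. We expand $b^j(X+p)$ and
$\sigma^j(X+p)$ in Taylor series around $X$. Before $\tau\wedge\tau'$ we
have $|p|\leq2R$, and
$\|\partial^\alpha b^j_t\|_\infty\leq C_j2^{(j+1)|\alpha|}\|b^j_t\|_{L^2}$,
with the same bound for $\sigma^j$. By dominated convergence for
ordinary and stochastic integrals, almost surely and for all $J'$,
  $$A'^{j,0}(J')-A^{j,0}(J')=D^j(J')+\sum_{\alpha\neq0}
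  \frac{2^{j|\alpha|}}{\alpha!}\int_{J'}p^\alpha\,\d A^{j,\alpha}.$$
The process $p$ is of class $C^1$, with $\dot p=q$. Integration by parts
gives
  $$\Big|\int_{J'}p^\alpha\,\d A^{j,\alpha}\Big|\leq
  \Big(r^{|\alpha|}+|\alpha|r^{|\alpha|-1}\int_J|q|\Big)
  \osc_JA^{j,\alpha}.$$
As $2^jr\leq1$, the sum over $\alpha$ is at most
  $$\Big(r+\int_J|q|\Big)2^j\sum_{\alpha\neq0}
  \frac{|\alpha|}{\alpha!}\osc_JA^{j,\alpha}.$$
Summing over $j$ proves the lemma. \fin

\medskip

Lemma \ref{pair} is hypothesis \eqref{hyp} of the averaging estimate,
and that estimate in turn bounds $u_J$. The next lemma combines the two.

\begin{lemma}\label{closing}
For a dyadic interval $I$ let $\Gamma_I=\Gamma\cap\{|I|U_I\leq1/40\}$.
Then
  $$\int_{\Gamma_I}U_I^2\,\d\Q\leq C\,\Sigma_N(I)^2.$$
\end{lemma}

\Proof. Let $g=2^{-j|\alpha|}\partial^\alpha b^j$,
$A_t=\int_0^{t\wedge\tau}g_s(X_s)\,\d s$ and
$\beta_j=2^{-j/2+2(j-N)_+/3}$. We first claim that, for all dyadic
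$J\subset I$,
  \begin{equation}\label{increment}
  \|A(J)\|_{L^2(\Gamma_I,\Q)}\leq C\beta_j\|g\|_J.
  \end{equation}
For $j=0$ this follows from \eqref{trivial}. For $j\geq1$, fix $\omega$
and restrict $\eta$ to the section of $\Gamma_I$. Lemma \ref{pair},
applied with $Z'=Z$, shows that \eqref{hyp} holds with $\ell=2^{-j}$ and
with the functions $2^{(j-N)_+}u$ in place of $u$. Let
$n=\lceil\frac43(j-N)_+\rceil$. By \eqref{mono}, every $I'\in\D_n(I)$
satisfies $2^{(j-N)_+}|I'|U_{I'}\leq1/40$. We apply Theorem
\ref{averaging} on each $I'$ to the function $\ch_Jg$. Summing over
these $2^n$ intervals costs a factor $2^{n/2}$, and taking the
expectation of the square proves \eqref{increment}.

A subinterval of $J$ with dyadic endpoints is a union of non-overlapping
dyadic intervals, at most two of each length. This gives the
Rademacher--Menshov inequality
  \begin{equation}\label{RM}
  \osc_JA\leq2\sum_{k\geq0}\Big(\sum_{J'\in\D_k(J)}|A(J')|^2\Big)^{1/2}.
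  \end{equation}
We use \eqref{increment} for $k\leq j$ and \eqref{trivial} for $k>j$,
and get
  $$\|\osc_JA\|_{L^2(\Gamma_I,\Q)}\leq C(1+j)\beta_j2^{|\alpha|}\|b^j\|_J.$$
Observe that $2^{j\wedge N}\beta_j=2^{j/2}2^{-(j-N)_+/3}$. By
\eqref{trivial}, the oscillation of the martingale part of
$A^{j,\alpha}$ has norm at most $C2^{|\alpha|}\|\sigma^j\|_J$, and
$2^{j\wedge N}\leq2^j2^{-(j-N)_+/3}$. Inserting both bounds into
\eqref{defu}, we find $\|u_J\|_{L^2(\Gamma_I,\Q)}\leq C\Sigma_N(J)$. The
lemma follows from \eqref{defU} and \eqref{additive}. \fin

\medskip

For $(e,\omega)\in\Gamma$, call a dyadic interval $I$ {\it bad} if
$|I|U_I>1/200$, and let $\nu_N(e,\omega)$ be the number of bad
intervals.

\begin{lemma}\label{count}
We have $\int_\Gamma\nu_N\,\d\Q\leq C\Sigma_N^{2/3}$. In particular this
integral is $o(N)$.
\end{lemma}

\Proof. By \eqref{mono} and $U_{[0,1]}<\infty$, only finitely many
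intervals are bad. Hence each bad interval contains a minimal one. Let
$I$ be a minimal bad interval, with halves $I_1,I_2$. Since
$u_I\leq u_{I_1}+u_{I_2}$,
  $$U_I^2=u_I^2+2^{-1/2}(U_{I_1}^2+U_{I_2}^2)\leq3(U_{I_1}^2+U_{I_2}^2).$$
So $|I|^2U_I^2\leq24/200^2\leq1/40^2$, that is,
$(e,\omega)\in\Gamma_I$. By Chebyshev's inequality and Lemma
\ref{closing},
  $$\Q(I\mbox{ is a minimal bad interval})\leq C|I|^2\Sigma_N(I)^2.$$
The number of bad intervals of length $2^{-n}$ is at most $2^n$. It is
also at most the number of minimal bad intervals of length $\leq2^{-n}$,
whose integral is bounded by $C4^{-n}\Sigma_N^2$ in view of
\eqref{additive}. Therefore
  $$\int_\Gamma\nu_N\,\d\Q\leq C\sum_{n\geq0}
  \min\big(2^n,4^{-n}\Sigma_N^2\big)\leq C\Sigma_N^{2/3}.$$
The last assertion follows from \eqref{littleo}. \fin

\begin{theorem}\label{stability}
For almost all pairs and all $s,t\in[0,1]$,
  \begin{equation}\label{stab}
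  |Z'_t-Z_t|\leq16^{1+\nu_N+\nu'_N}
  \big(2^{-N}+\Delta_N+|Z'_s-Z_s|\big).
  \end{equation}
\end{theorem}

\Proof. For a dyadic $I$ put
$H_I(t)=2^{-N}+\Delta_N+|p_t|+|I|\,|q_t|$. Let $n(I)$ be the number of
dyadic intervals contained in $I$ which are bad for at least one of the
two curves. We show by induction on $n(I)$ that
  $$H_I(t)\leq8\cdot16^{n(I)}H_I(s)\quad\mbox{for all }s,t\in I.$$
If $I$ is bad for neither curve, then $|I|(u_I+u'_I)\leq1/100$, and
Lemmas \ref{pair} and \ref{boot} give $|I|\osc_Iq\leq3H_I(s)$. Hence
  $$H_I(t)\leq2H_I(s)+2|I|\osc_Iq\leq8H_I(s).$$
Otherwise $n(I)=1+n(I_1)+n(I_2)$, where $I_1,I_2$ are the halves of $I$.
Since $H_{I_1}=H_{I_2}\leq H_I\leq2H_{I_1}$, the induction hypothesis
gives the constant $2\cdot8^2\cdot16^{n(I_1)+n(I_2)}=8\cdot16^{n(I)}$.
Taking $I=[0,1]$ we obtain \eqref{stab}. \fin

\section{Proof of Theorem \ref{main}}

{\it Uniqueness.} Let $Z,Z'$ be two regular flows. We apply Theorem
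\ref{stability} with $e=e'=z$, $s=0$ and $\Delta_N=0$. On
$\Gamma\cap\Gamma'\cap\{\nu_N+\nu'_N\leq N/8\}$ we get
  $$\sup_t|Z_t-Z'_t|\leq16\cdot2^{-N/2}.$$
By Lemma \ref{count}, the measure of
$\Gamma\cap\Gamma'\cap\{\nu_N+\nu'_N>N/8\}$ tends to $0$. Thus $Z=Z'$
a.e. on $\Gamma\cap\Gamma'$, and we let $R\ra\infty$.

\medskip

{\it Existence.} Mollifying in $(t,x)$ and cutting off, we obtain smooth
compactly supported coefficients $(b^{(n)},\sigma^{(n)})$. They converge
to $(b,\sigma)$ in $L^2_tH^{1/2}_{loc}\times L^2_tH^1_{loc}$ and satisfy
(iii) with functions $L^{(n)}$ bounded in $L^2([0,1])$. The vector
fields in \eqref{SDE} are divergence free and the Stratonovich
correction vanishes. So the corresponding flows $Z^{(n)}$ preserve $\L$
\cite[Section 4.3]{Kunita}. By It\^o's formula,
$\log(1+|Z^{(n)}_t|^2)$ is a semimartingale whose drift and quadratic
variation are bounded uniformly in $n$ and $z$. Hence, for every real
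$k$,
  \begin{equation}\label{moments}
  \sup_n\E\sup_{t\leq1}\big(1+|Z^{(n)}_t(z)|^2\big)^k\leq C_k(1+|z|^2)^k.
  \end{equation}

Fix $\rho>0$ and apply Theorem \ref{stability} to $Z^{(n)}$ and
$Z^{(l)}$. By \eqref{moments}, Lemma \ref{count} and \eqref{Delta},
  \begin{align*}
  &(\L\times\P)\Big(|z|\leq\rho,\
  \sup_t|Z^{(n)}_t-Z^{(l)}_t|>32\cdot2^{-N/2}\Big)\\
  &\quad\leq\frac{C_\rho}{R^2}+\frac{C_R}N\sup_i\big(\Sigma^{(i)}_N\big)^{2/3}
  +C_R4^NN^2\big(\|\chi(b^{(n)}-b^{(l)})\|_{[0,1]}^2
  +\|\chi(\sigma^{(n)}-\sigma^{(l)})\|_{[0,1]}^2\big).
  \end{align*}
We let $n,l\ra\infty$, then $N\ra\infty$ using the uniformity in
\eqref{littleo}, and finally $R\ra\infty$. It follows that $Z^{(n)}$
converges, locally in $\L\times\P$-measure and uniformly in $t$, to a
jointly measurable map $Z$. For a.e. $z$ the limit is continuous and
adapted, and it satisfies \eqref{moments} by Fatou's lemma.

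Let $\psi\in C_c(\R^{2d})$. By \eqref{moments} with $k=-d-1$, the
functions $z\mapsto\E\sup_t|\psi(Z^{(n)}_t(z))-\psi(Z_t(z))|$ are
dominated by an integrable function, so their integrals tend to $0$.
Hence almost surely $\int\psi(Z_t)\,\d\L=\int\psi\,\d\L$ for all $t$.
Taking countably many $\psi$, we see that almost surely every $Z_t$
preserves $\L$.

In particular \eqref{occupation} holds for $Z$, as well as for
$Z^{(n)}$. We use it to replace both $b^{(n)}(X^{(n)})$ and $b(X)$ by
the values of a fixed continuous function $b^{(l)}$, with an error which
is small for large $n,l$. This shows that
  $$\int_0^1\big|b^{(n)}_t(X^{(n)}_t)-b_t(X_t)\big|^2\,\d t\ra0$$
locally in measure, and the same holds for $\sigma$. We may therefore
pass to the limit in the equation, and $Z$ is a regular flow.

\medskip

{\it Injectivity.} Fix $R$. By Lemma \ref{count} there is a sequence
$N_k\ra\infty$ such that $\nu_{N_k}/N_k\ra0$ a.e. on $\Gamma$. Fix a
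typical $\omega$ and any $t$, and let $G_k$ be the set of points $z$ in
the section $\Gamma_\omega$ with $\nu_{N_k}\leq N_k/16$. Let $Q$ be a
dyadic cube of side $2^{-N_k}$. By \eqref{stab} with $Z'=Z$, almost
every pair of points of $G_k\cap Z_t^{-1}(Q)$ is at distance at most
$C2^{-N_k/2}$. Define $\Psi_k$ on $Q$ as the barycenter of this set, or
as $0$ if the set is negligible. Then $\Psi_k(Z_t(z))\ra z$ for a.e.
$z\in\Gamma_\omega$. So $Z_t$ is injective on $\Gamma_\omega$ minus a
negligible set. As $R\ra\infty$ the sets $\Gamma_\omega$ increase to a
set of full measure, which completes the proof. \fin

\medskip

The conclusion of \cite{Luo} follows in our setting.

\begin{corollary}
Under the assumptions of Theorem \ref{main}, the standard Gaussian
measure $\gamma$ on $\R^{2d}$ is quasi-invariant under $Z_t$, and the
density $K_t$ of $(Z_t)_\#\gamma$ satisfies
$\E\int K_t|\log K_t|\,\d\gamma<\infty$.
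\end{corollary}

\Proof. Since $Z_t$ preserves $\L$ and is a.e. invertible,
$K_t(Z_t(z))=\exp\big(\frac12|Z_t(z)|^2-\frac12|z|^2\big)$. Thus the
integral equals
$\frac12\E\int\big||Z_t(z)|^2-|z|^2\big|\,\d\gamma(z)$, which is finite
by \eqref{moments}. \fin

\medskip

Next we take $\sigma=0$ and turn to the Liouville (or linear Vlasov)
equation
  \begin{equation}\label{Liouville}
  \partial_tf+\<v,\nabla_xf\>+\<b_t(x),\nabla_vf\>=0.
  \end{equation}
By a {\it bounded solution} we mean a distributional solution which is a
narrowly continuous curve of uniformly bounded probability densities.

\begin{theorem}\label{PDE}
Let $b$ satisfy {\rm(i)} and {\rm(iii)}. For every bounded probability
density $f_0$, equation \eqref{Liouville} has exactly one bounded
solution, namely $f_t=f_0\circ Z_t^{-1}$. In particular every bounded
solution is renormalized and conserves all $L^p$ norms.
\end{theorem}

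\Proof. The formula defines a solution by Theorem \ref{main}.
Conversely, let $f$ be a bounded solution. By (iii), the vector field
$(v,b)$ divided by $1+|z|$ is integrable with respect to
$f_t\,\d z\,\d t$. Under this condition the superposition principle
\cite[Theorem 3.2]{Ambrosio08} provides a probability measure $\eta$ on
the integral curves of the field, whose marginal at time $t$ is
$f_t\L$. This is a regular family. We compare each curve with the
trajectory of the flow $Z$ having the same starting point. The proof of
uniqueness above shows that they coincide for $\eta$-a.e. curve. Hence
$f_t\L=(Z_t)_\#(f_0\L)$. \fin

\medskip

\noindent{\bf Proof of Theorem \ref{holder}.} By Girsanov's theorem
there is a weak solution, and the law of any solution is equivalent to
that of the process with $b=0$. By the Yamada--Watanabe theorem it is
enough to prove pathwise uniqueness.

Let $b^j$ now denote the Littlewood--Paley terms of $b$ itself. Then
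$g=2^{-j|\alpha|}\partial^\alpha b^j$ satisfies
$\|g\|_\infty\leq C2^{|\alpha|}2^{-j\theta}$, where constants may now
depend on $b$ and $\sigma$. Put
$A^{j,\alpha}_t=\int_0^tg_s(X_s)\,\d s$ and
  $$u=\sum_j2^j\sum_\alpha\frac{1+|\alpha|}{\alpha!}
  \osc_{[0,1]}A^{j,\alpha}.$$
We claim that $u<\infty$ almost surely. Since $u$ is a function of the
path $X$, we may check this for $X_t=x+tv+\sigma\int_0^tw_s\,\d s$.

For this process and $s<t$, the conditional covariance of $V_s$ given
$X_s$ is $\frac s4\sigma\sigma^\ast$. So, given $X_s$, the variable
$X_t$ is Gaussian with covariance at least
$\frac14s(t-s)^2\sigma\sigma^\ast$. For $j\geq1$, the decay of the heat
semigroup on functions with spectrum in an annulus
\cite[Lemma 2.4]{BCD} gives
  $$\big|\E[g_t(X_t)\,|\,X_s]\big|\leq C\|g\|_\infty e^{-c4^js(t-s)^2}.$$
Expanding the square and integrating in $t$, we get
  $$\E|A^{j,\alpha}(J)|^2\leq C2^{-j}\|g\|_\infty^2\int_Js^{-1/2}\,\d s.$$
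We use this in \eqref{RM} for $k\leq j$, and the bound
$|A^{j,\alpha}(J)|\leq|J|\,\|g\|_\infty$ for $k>j$. The result is
  $$\|u\|_{L^2(\P)}\leq C\sum_j(1+j)2^{j(1/2-\theta)}<\infty,$$
which proves the claim.

Let $Z,Z'$ be two solutions with the same noise and starting point. The
noise cancels in $q$, and the proof of Lemma \ref{pair} applies path by
path, without localization. Letting $N\ra\infty$ in it gives
  $$\osc_Jq\leq(u+u')\Big(\sup_J|p|+\int_J|q|\,\d t\Big).$$
Applying Lemma \ref{boot} on consecutive dyadic intervals with
$|J|(u+u')\leq1/20$, we conclude that $p=q=0$. \fin

\section{Proof of Theorem \ref{sharp}}

For $n\geq1$ let $t_n=1/n$, $h_n=t_n-t_{n+1}$ and
$\delta_n=2^{-n}h_n^2$. Choose smooth $1$-periodic functions $S_n$ with
$|S_n|\leq1$ and $|S_n'|\leq C/h_n$, such that $S_n'=1$ at distance at
least $h_n/4$ from $\Z$. Choose smooth functions $\kappa_n\geq0$,
supported in $[t_{n+1},t_{n+1}+\delta_n]$, with
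  $$\int\kappa_n\,\d t=\frac6{h_n},\qquad
  \kappa_n+\delta_n|\kappa_n'|\leq\frac C{h_n\delta_n}.$$
Define
  $$F(t,x)=\sum_{n\geq1}\kappa_n(t)\,2^{-n}S_n(2^nx),\qquad(t,x)\in\R^2.$$
The $n$-th term is bounded by $Ch_n^{-3}$, its first derivatives in
$(t,x)$ are bounded by $C2^nh_n^{-5}$, and it vanishes outside a time
interval of length $2^{-n}$. By interpolation, its norms in
$L^2_tC^\theta_b(\R)$ and in $H^\theta_{loc}(\R^2)$ are
$O(2^{n(\theta-1/2)}h_n^{-5})$. So $F$ belongs to these spaces for all
$\theta<1/2$, and similarly to $L^p_{loc}(\R^2)$ for all $p<\infty$.

Let $\lambda\geq1$ and $y\in C^1([0,1])$, and consider
  \begin{equation}\label{kicked}
  \ddot x_t=\lambda F(t,x_t+y_t).
  \end{equation}
For $z\in\R^2$ let $Y_t(z)=(x_t,\dot x_t)$ be the solution with
$Y_1(z)=z$. For $t>0$, $Y_t$ is an area preserving diffeomorphism. Since
$\int\|F(t,\cdot)\|_\infty\d t<\infty$, it converges locally uniformly
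to a map $Y_0$ as $t\ra0$.

\begin{lemma}\label{collapse}
Every Borel set on which $Y_0$ is injective is negligible.
\end{lemma}

\Proof. We first construct a nonzero solution of
$\ddot p=\lambda(\sum_n\kappa_n)p$ on $(0,1]$ which decays quickly at
$0$. Consider the solution with $p_{t_k}=0$ and $\dot p_{t_k}>0$,
normalized by $p_1+\dot p_1=1$. It is nonnegative, increasing and convex
on $[t_k,1]$. For $n<k$ we have $\dot p\geq6p_{t_{n+1}}/h_n$ on
$[t_{n+1}+\delta_n,t_n]$, an interval of length at least $h_n/2$. Hence
$p_{t_n}\geq4p_{t_{n+1}}$. Letting $k\ra\infty$ along a subsequence, we
obtain a nonzero solution on $(0,1]$ with
  $$0\leq p\leq4^{1-n}\ \mbox{ on }(0,t_n],\qquad
  0\leq\dot p\leq4^{1-n}/h_n\ \mbox{ on }(0,t_{n+1}].$$
In particular $(p_t,\dot p_t)\ra0$ as $t\ra0$.

Let $G$ be a bounded Borel set of positive measure. Say that $z$ is good
at step $n$ if $2^n(x_{t_{n+1}}+y_{t_{n+1}})$ is at distance at least
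$h_n$ from $\Z$. As $Y_{t_{n+1}}$ preserves area and the sets $Y_t(G)$
are uniformly bounded, the points of $G$ which are not good at step $n$
have measure $O(h_n)$. By the Borel--Cantelli lemma there are $n_0$ and
a subset $G'\subset G$ of positive measure whose points are good at all
steps $n\geq n_0$.

On the support of $\kappa_n$, the quantity $2^n(x_t+y_t)$ moves by
$O(2^n\delta_n)=O(h_n^2)$. After increasing $n_0$, this is at most
$h_n/4$. There is also $s_0>0$ such that $s_02^n4^{1-n}\leq h_n/4$ for
all $n$. So, for $z\in G'$, $|s|\leq s_0$ and $n\geq n_0$, the points
$2^n(x_t+y_t)$ and $2^n(x_t+sp_t+y_t)$ lie in a common interval on which
$S_n'=1$. Therefore $x+sp$ solves \eqref{kicked} on $(0,t_{n_0}]$, and
it has the same position and velocity at time $0$ as $x$.

The set $Y_{t_{n_0}}(G')$ has positive measure, so it meets all its
sufficiently small translates. Thus it contains two points which differ
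by $s(p_{t_{n_0}},\dot p_{t_{n_0}})\neq0$, with $|s|\leq s_0$. The
corresponding points of $G'$ have the same image under $Y_0$. \fin

\medskip

\noindent{\bf Proof of Theorem \ref{sharp}.} (a) Let
$b_t(x)=(F(t,x^1),0,\dots,0)$, and let $y$ be the first component of
$\sigma\int_0^\cdot w_s\,\d s$. Then $X^1-y$ solves \eqref{kicked} with
$\lambda=1$, and the other coordinates feel no force. Hence the state at
time $1$ determines the state at time $0$, through a Borel map $\Phi$.
Up to affine bijections, $\Phi$ is the product of $Y_0$ with the
identity of $\R^{2d-2}$. For any selection, the measure $(Z_1)_\#\L$ is
carried by the Borel set $\{z:Z_1(\Phi(z))=z\}$, on which $\Phi$ is
injective. This set is negligible by Lemma \ref{collapse} and Fubini's
theorem.

(b) Let $b(x)=(F(x^2,x^1),0,\dots,0)$, where superscripts denote
coordinates, and let
  $$O=\{-1/4<x^2<0,\ 1/2<v^2<1\}.$$
For a solution starting in $O$ we have $X^2_t=x^2+tv^2$, and
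$c:=X^2_1\in(0,1)$. The motion is free as long as $X^2\leq0$.
Afterwards $X^1$, as a function of $X^2$, solves \eqref{kicked} with
$y=0$ and $\lambda=1/|v^2|^2$. So, when all the other coordinates are
fixed, the map from $(X^1_1,V^1_1)$ to $(X^1_0,V^1_0)$ is
$Y_0\circ Y_c^{-1}$ up to linear bijections. We conclude as in (a). \fin

\begin{remark}
Theorem \ref{PDE} also fails for the force in (a). Take $d=1$,
$\lambda=1$, $y=0$, and a ball $B\subset\R^2$ with normalized Lebesgue
measure. By Lemma \ref{collapse} there is a Borel set $G\subset B$ such
that $\ch_G$ differs from its conditional expectation given $Y_0$.
Pushing these two densities forward by $Y_t$ and normalizing, we obtain
two different bounded solutions of \eqref{Liouville} with the same
initial value.
\end{remark}

\end{document}
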